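\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cG}{\mathcal G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ur}{{\rm ur}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title{Class field towers of extensions of cyclotomic number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11R37; Secondary 11R29, 11R18, 11G05}

\begin{document}

\begin{abstract}
Let $p\ge7$ be prime. We show that a normal number field containing
$\zeta_p$ has an infinite $p$-class field tower as soon as four rational
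primes other than $p$ have ramification index divisible by $p$, whatever
its degree. Consequently, for almost all elliptic curves over $\Q$, every
$n$-division field with $n>1$ has an infinite class field tower. For the
fields $\Q(\zeta_p,\sqrt[p]{a})$ we prove that the $p$-class rank grows
quadratically with the number of ramified primes when $p$ is large, and
that for regular $p$ four is the least number of ramified primes forcing
an infinite $p$-tower.
\end{abstract}

\maketitle

{\sc Lemmermeyer} \cite{Le} shows that a large plus class number makes the
class field tower of $\Q(\zeta_p)$ infinite, and he studies the growth of
$p$-class groups in ramified cyclic extensions. That $\Q(\zeta_p)$ has an
infinite tower for infinitely many primes $p$ follows from a conjecture of
{\sc Hardy} and {\sc Littlewood} \cite{JM}; we have not been able to remove
this hypothesis. We treat instead the ramified extensions of $\Q(\zeta_p)$,
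and find that a fixed set of ramified primes suffices for every $p$. The
main result is Theorem~\ref{T1}.

\section{The Golod--Shafarevich Inequality}

This section contains the algebra that we need. Throughout, $p$ is an odd
prime and $\F=\F_p$; ideals and subgroups are understood to be closed.

Let $A=\F\langle\langle X_1,\dots,X_d\rangle\rangle$ be the ring of
noncommutative power series, and give $X_i$ an integral degree $w_i\ge1$.
Let $A_m$ be the ideal of series all of whose monomials have degree
$\ge m$, and put $I=A_1$. The following form of the theorem of {\sc Golod}
and {\sc Shafarevich} \cite{GS} is known (see {\sc Vinberg} \cite{Vi} and
{\sc Ershov}'s survey \cite{Er}). We give the proof because our relations
may have linear terms.

\begin{prop}\label{P1}
Let $J$ be the ideal generated by $y_1,\dots,y_r$, where $y_l\in A_{m_l}$
and $m_l\ge1$. If the polynomial
\begin{equation}\label{EP}
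 P(x)=1-\sum_i x^{w_i}+\sum_l x^{m_l}
\end{equation}
is negative at some $x\in(0,1)$, then $A/J$ is infinite.
\end{prop}

\begin{proof}
Put $c_m=\dim A/(J+A_{m+1})$, so that $c_m=0$ for $m<0$. For $m\ge0$ we have
$$I=\bigoplus_i AX_i,\qquad A_{m+1}=\bigoplus_i A_{m+1-w_i}X_i,\qquad
  J=\bigoplus_i JX_i+\sum_l Ay_l .$$
Hence $I/(JI+A_{m+1})$ has dimension $\sum_i c_{m-w_i}$, and the image of
$Ay_l$ in it has dimension at most $c_{m-m_l}$. Dividing by these images
leaves $I/(J+A_{m+1})$, so
$$c_m-1\ \ge\ \sum_i c_{m-w_i}-\sum_l c_{m-m_l}.$$
If $A/J$ is finite, then $\sum c_mx^m$ converges on $(0,1)$, and there
$P(x)\sum c_mx^m\ge 1/(1-x)>0$.
\end{proof}

Now let $\Delta$ be a cyclic group of order $f\ge2$ with a faithful
character $\omega:\Delta\to\F^\times$. An element of an
$\F[\Delta]$-module has {\em weight} $j$ if $\Delta$ acts on it by
$\omega^j$; we always take $1\le j\le f$. We write $\F(j)$ for the
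one-dimensional module with character $\omega^j$. Assume that all
$w_i\le f$, and let $\Delta$ act on $A$ by giving $X_i$ the weight $w_i$.
The weight of a monomial is then congruent to its degree modulo $f$, and
therefore
\begin{equation}\label{EW}
\begin{aligned}
 y\in I \text{ of weight } j\ &\Longrightarrow\ y\in A_j,\\
 y\in I^2 \text{ of weight } 1\ &\Longrightarrow\ y\in A_{f+1}.
\end{aligned}
\end{equation}
The use of an automorphism to make relations deeper goes back to {\sc Koch}
and {\sc Venkov} \cite{KV}; see also {\sc Kisilevsky} and {\sc Labute}
\cite{KL}, and {\sc Hamza} \cite{Ha} for filtrations with the action of a
cyclic group. We need the following standard fact.

\begin{prop}\label{P2}
Let $\Delta$ act on a finitely presented pro-$p$ group $\cG$, and let
$\alpha_j$ and $\beta_j$ be the dimensions of the weight $j$ parts of
$H_1(\cG,\F)$ and $H_2(\cG,\F)$. Then there is an equivariant isomorphism
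$\F[[\cG]]\simeq A/J$, where, for $1\le j\le f$, the ring $A$ has $\alpha_j$
variables of degree $j$ and the ideal $J\subseteq I^2$ has $\beta_j$
generators of weight $j$.
\end{prop}

\begin{proof}
As $p\nmid f$, eigenvectors lift to eigenvectors. Let $I_\cG$ be the
augmentation ideal of $B=\F[[\cG]]$. Lifting an eigenbasis of
$I_\cG/I_\cG^2=H_1(\cG,\F)$ gives an equivariant surjection $A\to B$ with
kernel $J\subseteq I^2$. In the exact sequence
$0\to J/JI\to I/JI\to B\to\F\to0$ the $B$-module $I/JI$ is free, so
$H_2(\cG,\F)\simeq J/(IJ+JI)$. By Nakayama's lemma, lifts of an eigenbasis
of this space generate $J$.
\end{proof}

\section{Generators and Relations}\label{S2}

We apply this to the following situation. Let $k$ be a number field of
degree $n=r_1+2r_2$, put $K=k(\zeta_p)$ and $\Delta=\Gal(K/k)$, and let
$\omega$ be the cyclotomic character. We assume:
\begin{equation}\label{EH}
\begin{gathered}
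 f=(K:k)\ge2,\text{ and each of the $s$ primes of $k$ above $p$}\\
 \text{has only one extension to $K$.}
\end{gathered}
\end{equation}
This holds, with $f=p-1$, if $p$ is unramified in $k$.

Let $L/K$ be a finite extension. We call a finite prime $v$ of $k$
{\em radical in $L$} if there is an $a_v\in k_v^\times$ such that
$$E_v=k_v(\zeta_p,\sqrt[p]{a_v}\,)$$
is ramified over $k_v(\zeta_p)$ and, for every $w\mid v$, is contained in
the maximal unramified extension $L_w^\ur$ of $L_w$. For $v\nmid p$ this
just means that $p\mid e(w/v)$ for all $w\mid v$. If $k_v=\Q_p$, then $E_v$
is ramified over $\Q_p(\zeta_p)$ whenever $a_v$ is not a $p$-th power, since
$E_v/\Q_p$ is then nonabelian.

Fix a set $S$ of $t$ primes that are radical in $L$. Let $M$ be the maximal
pro-$p$ extension of $K$ that is unramified outside $S$ and whose
localizations above each $v\in S$ lie in $E_v^\ur$. Then $M/k$ is normal
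and $LM/L$ is unramified. Put $G=\Gal(M/K)$ and
\begin{equation}\label{EPS}
 P_S(x)=1-(t-r_2-1)x+\sum_{j=2}^{f}e_jx^j+(t+s-1)x^{f+1}
        +\sum_{v\in S}\theta_v(x).
\end{equation}
Here $e_j=r_2$ for odd $j$ and $e_j=r_1+r_2$ for even $j$, except that $e_f$
is smaller by $1$, and
$$\theta_v(x)=\begin{cases}
 x^{f+1}&\text{if } v\mid p,\\
 x^p&\text{if $v\nmid p$ is inert in $K$},\\
 x^p+x^{p+1}+\dots+x^{p+f-1}&\text{otherwise.}\end{cases}$$
In all cases $\theta_v(x)\le x^{f+1}/(1-x)$ for $0<x<1$.

\begin{prop}\label{P3}
There is a $\Delta$-equivariant isomorphism $\F[[G]]\simeq A/J$, with $J$
generated by elements $y_l\in A_{m_l}$, such that $y_l$ has weight $m_l$
whenever $m_l\le f$, and such that the polynomial \eqref{EP} is
$$P_S(x)-c\,(x-x^{f+1})$$
for an integer $c$ with $0\le c\le\rank\Cl_p(k)$. In particular, if $P_S$ is
negative somewhere in $(0,1)$, then $L$ has an infinite $p$-class field
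tower.
\end{prop}

\begin{proof}
Let $\Sigma$ consist of $S$ and the primes above $p$ and $\infty$. Let $u$
be the number of primes of $S$ above $p$, and $c$ the $p$-rank of the
$\Sigma$-class group of $k$. Let $\Omega$ be the maximal pro-$p$ extension
of $K$ unramified outside $\Sigma$, and put $\cG=\Gal(\Omega/K)$. By the
Schur--Zassenhaus theorem, $\cG$ has a complement in $\Gal(\Omega/k)$,
unique up to conjugacy. We choose one, and so let $\Delta$ act on $\cG$ and
on its quotient $G$. We first present $\cG$, and then add the local
relations that define $G$.

\smallskip
a) {\em The group $\cG$.} Let $G_\Sigma(k)$ be the Galois group of the
maximal extension of $k$ unramified outside $\Sigma$, and put
$h^i(j)=\dim H^i(G_\Sigma(k),\F(j))$. Inflation from $\cG$ to $G_\Sigma(K)$
is bijective on $H^1(\,\cdot\,,\F)$ and injective on $H^2(\,\cdot\,,\F)$.
Twisting and taking $\Delta$-invariants, we get $\alpha_j=h^1(j)$ and
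$\beta_j\le h^2(j)$ in Prop.~\ref{P2}. After adding relations equal to $0$,
we have exactly $h^2(j)$ relations of weight $j$. By \eqref{EW} they lie in
$A_j$ if $j\ge2$, and in $A_{f+1}$ if $j=1$.

{\sc Tate}'s Euler characteristic formula \cite[(8.7.4)]{NSW} states that
$$h^0(j)-h^1(j)+h^2(j)=\sum_{v\mid\infty}\dim H^0(k_v,\F(j))-n .$$
It gives
\begin{equation}\label{E1}
 h^2(j)-h^1(j)+n=e_j\qquad(2\le j\le f).
\end{equation}
Since $\zeta_p\notin k$, Kummer theory and the unit theorem give $h^1(1)$,
and Tate's formula then gives $h^2(1)$:
\begin{equation}\label{E2}
 h^1(1)=r_1+r_2-1+(t-u+s)+c,\qquad h^2(1)=t-u+s-1+c .
\end{equation}

\smallskip
b) {\em Primes $v\mid p$.} Let $\cG_v$ be the Galois group of the maximal
pro-$p$ extension of $K_v=k_v(\zeta_p)$, and put $n_v=(k_v:\Q_p)$. By
\eqref{EH} we have $\Gal(K_v/k_v)=\Delta$, so $\Delta$ acts on $\cG_v$. As
complements are conjugate, we can choose the prime of $\Omega$ above $v$ so
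that $\cG_v\to\cG$ is equivariant. By the local Euler characteristic formula
and local duality \cite[(7.3.1), (7.2.6)]{NSW},
$$H_1(\cG_v,\F)\simeq\F[\Delta]^{n_v}\oplus\F(1)\oplus\F .$$

The condition imposed on $M$ at $v$ is that $\cG_v\to G$ factor through a
quotient $Q=\cG_v/N$. If $v\notin S$, then $Q=\Z_p$ is the unramified
quotient, with $H_1(Q,\F)=\F$ and $H_2(Q,\F)=0$. If $v\in S$, then
$Q=\Z_p\times\Gal(E_v/K_v)$, and the second factor is $\F(1)$; thus
$H_1(Q,\F)=\F\oplus\F(1)$ and $H_2(Q,\F)=\F(1)^2$. There is an exact
sequence
$$H_2(Q,\F)\lra N/N^p[N,\cG_v]\lra H_1(\cG_v,\F)\lra H_1(Q,\F)\lra0 .$$
Let $I_v$ be the augmentation ideal of $\F[[\cG_v]]$, and $\fn$ the ideal
generated by $N-1$. The map $g\mapsto g-1$ sends $N/N^p[N,\cG_v]$ onto
$\fn/(I_v\fn+\fn I_v)$, compatibly with the maps to
$H_1(\cG_v,\F)=I_v/I_v^2$. Hence $\fn$ is generated by
\begin{enumerate}
\item[i)] $n_v$ elements of each weight $1,\dots,f$;
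\item[ii)] one more element of weight $1$, if $v\notin S$;
\item[iii)] two more elements of weight $1$, both in $I_v^2$, if $v\in S$.
\end{enumerate}
We map these to $\F[[\cG]]$ and lift them to elements of the same weight in
$I$, and in $I^2$ in case iii). Summing over $v\mid p$ and using \eqref{EW},
we obtain $n$ relations in $A_j$ for each $j\le f$, another $s-u$ in $A_1$,
and $2u$ in $A_{f+1}$.

\smallskip
c) {\em Primes $v\in S$ not above $p$.} The inertia groups of $\cG$ above $v$
are procyclic, and their $p$-th powers must vanish in $G$. Let $\tau$
generate one of them, and lift $\tau-1$ to $z\in I$. Then $z^p\in A_p$ lifts
$\tau^p-1$. If $v$ is inert in $K$, all inertia groups above $v$ are
conjugate in $\cG$, and this relation suffices. In general we need the
$\Delta$-conjugates of $z^p$, or equivalently its $f$ weight components. For
$p\le m<p+f$, the component of weight congruent to $m$ lies in $A_m$. This
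contributes $\theta_v(x)$.

\smallskip
We have now presented $\F[[G]]$. By \eqref{E2} the coefficient of $x$ in
\eqref{EP} is
$$-h^1(1)+n+s-u=-(t-r_2-1+c),$$
and by \eqref{E1} the coefficient of $x^j$ is $e_j$ for $2\le j\le f$.
Steps a) and b) also give $h^2(1)+2u=(t+s-1)+u+c$ relations in $A_{f+1}$.
This proves the formula. If $P_S(x)<0$ for some $x\in(0,1)$, then $G$ is
infinite by Prop.~\ref{P1}, and $LM/L$ is an infinite unramified pro-$p$
extension.
\end{proof}

\begin{rem}
The class group of $K$ and the splitting of $S$ in $K$ affect $h^1(j)$ and
$h^2(j)$, but they cancel in \eqref{E1}. The $e_j$ count the units of $K$.
In the classical inequality all units are charged to $x^2$; here they are
spread over the degrees $2,\dots,f$, so their total contribution stays
bounded as $p$ grows.
\end{rem}

\section{Infinite Class Field Towers}

In the criteria of {\sc Brumer} \cite{Br} and {\sc Schoof} \cite{Sch}, the
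required number of ramified primes grows with the degree. For a cyclic
extension of degree $p$ of $\Q(\zeta_p)$, Schoof's criterion asks for more
than $p$ ramified prime ideals. The constructions of {\sc Furuta} \cite{Fu},
{\sc Leshin} \cite{Les}, and {\sc Liu} and {\sc Xing} \cite{LX} use primes
$q\equiv1\bmod p$, which must change with $p$. We need neither restriction.

\begin{thm}\label{T1}
Let $p\ge7$, and let $L$ be a number field containing $\zeta_p$ in which at
least four rational primes are radical. Then $L$ has an infinite $p$-class
field tower. The same holds for $p=5$ with five primes, and for $p=3$ with
six.
\end{thm}

\begin{proof}
For $k=\Q$ the polynomial \eqref{EPS} is
\begin{equation}\label{EQ}
 P_S(x)=1-(t-1)x+(x^2+x^4+\dots+x^{p-3})+t\,x^p+\sum_{q\in S}\theta_q(x),
\end{equation}
the bracket being empty for $p=3$. If $p\ge7$ and $t=4$, then
$$P_S(\tfrac12)\le1-\tfrac32+\tfrac13+\tfrac{12}{128}<0 .$$
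If $p=5$ and $t=5$, then
$P_S(\frac13)\le1-\frac43+\frac19+\frac{25}{486}<0$. If $p=3$ and $t=6$,
then $P_S(\frac13)\le1-\frac53+\frac{15}{27}<0$. Now apply Prop.~\ref{P3}.
\end{proof}

\begin{cor}\label{C1}
Let $a\in\Q^\times$ and $p\ge7$. If the primes ramified in
$\Q(\zeta_p,\sqrt[p]{a}\,)/\Q(\zeta_p)$ lie above at least four rational
primes, then $\Q(\zeta_p,\sqrt[p]{a}\,)$ has an infinite $p$-class field
tower.
\end{cor}

\begin{proof}
These rational primes are radical, with $a_v=a$.
\end{proof}

\noindent{\bf Example.}
a) The splitting field of $X^p-210$ has an infinite $p$-class field tower for
every prime $p\ge7$.

b) Suppose that $a>1$ is an integer free of $p$-th powers, with $p\nmid a$
and $a^{p-1}\not\equiv1\bmod p^2$. Then $p$ is radical in
$\Q(\zeta_p,\sqrt[p]{a}\,)$, and this field has root discriminant
$$p^{\frac{p-2}{p-1}+\frac2p}\prod_{q\mid a}q^{1-\frac1p}.$$
As $60^6\equiv15\bmod49$, the field $\Q(\zeta_7,\sqrt[7]{60}\,)$ has an
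infinite $7$-class field tower. Its root discriminant is
$7^{47/42}\,30^{6/7}<162.9$.

c) Take $p=5$ and $a=42$. We have $42^4\equiv21\bmod25$, and $2$, $3$, $7$
are inert in $\Q(\zeta_5)$. For $S=\{2,3,5,7\}$ we get
$P_S(x)=1-3x+x^2+8x^5$, which is negative at $x=0.48$. So
$\Q(\zeta_5,\sqrt[5]{42}\,)$ has an infinite $5$-class field tower. Its root
discriminant is $5^{23/20}\,42^{4/5}<126.6$.

The examples of small root discriminant given in \cite{LX} for $p=7$ and
$p=5$ have root discriminants $1608.8$ and $1196.2$.

\medskip

A bounded number of primes is enough over any base field.

\begin{thm}\label{T2}
For every number field $k$ there is a $p_0$ with the following property. If
$p\ge p_0$, and if $L$ is a finite extension of $k(\zeta_p)$ in which more
than $r_2+2+2\sqrt{r_1+r_2}$ primes of $k$ are radical, then $L$ has an
infinite $p$-class field tower.
\end{thm}

\begin{proof}
Put $r=r_1+r_2$, and let $t$ be the least integer exceeding
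$r_2+2+2\sqrt r$. If $p$ is unramified in $k$, then \eqref{EH} holds with
$f=p-1$. Take $x=1/(1+\sqrt r\,)$. Since $e_j\le r$, we have
$$\frac{P_S(x)}x\le\frac1x-(t-r_2-1)+\frac{rx}{1-x}+O(x^{p-1})
  =r_2+2+2\sqrt r-t+O(x^{p-1}),$$
where the implied constant depends only on $k$. This is negative for
large $p$.
\end{proof}

{\sc Joshi} and {\sc McLeman} \cite{JM} proved that, for an elliptic curve
$E/\Q$ without complex multiplication, $\Q(E[m])$ has an infinite class field
tower for almost all $m$ prime to a fixed integer. Their $m$ have many prime
factors. Theorems \ref{T1} and \ref{T2} cover prime values of $m$.

\begin{cor}\label{C2}
Let $E/\Q$ be an elliptic curve with invariant $j$.
\begin{enumerate}
\item If four primes divide the denominator of $j$, then $\Q(E[p])$ has an
infinite $p$-class field tower for every prime $p\ge7$ that divides none of
their exponents.
\item If eight primes divide the denominator of $j$ exactly once, then
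$\Q(E[m])$ has an infinite class field tower for every integer $m>1$. This
holds for a set of curves of density $1$, when they are ordered by height.
\end{enumerate}
More generally, let $X$ be an abelian variety over $k$ that fails to have
potentially good reduction at more than $r_2+2+2\sqrt{r_1+r_2}$ primes. Then
$k(X[p])$ has an infinite $p$-class field tower for all but finitely many
primes $p$.
\end{cor}

\begin{proof}
By the Weil pairing, $\zeta_p\in\Q(E[p])$. If $v_q(j)<0$, then $E$ is a
quadratic twist over $\Q_q$ of a Tate curve whose period $a_q$ has valuation
$-v_q(j)$ \cite[Ch.~V]{Si}. The projective representation on $E[p]$ is
unchanged by the twist and cuts out $\Q_q(\zeta_p,\sqrt[p]{a_q}\,)$. So $q$
is radical in $\Q(E[p])$ if $p\nmid v_q(j)$, also when $q=p$. This
proves (1).

An infinite class field tower passes to finite extensions, so in (2) we may
assume that $m$ is prime. For odd $m$ use Theorem \ref{T1}. The field
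$\Q(E[2])$ contains the square root of the discriminant of $E$. It generates
a quadratic field with at least eight ramified primes, whose $2$-class field
tower is infinite \cite{GS,Sch}. For $q\ge5$, the curves $y^2=x^3+ax+b$ with
$v_q(4a^3+27b^2)=1$ have $v_q(j)=-1$, and this condition on $(a,b)$ has
density $(q-1)^2/q^3$. These are independent congruence conditions and the
sum of their densities diverges, so almost all curves satisfy eight of them.

Finally, let $v$ be one of the given primes for $X$. Over a finite extension
of $k_v$ the reduction is semistable with positive toric rank, and inertia
acts on $X[p]$ through the monodromy pairing modulo $p$ \cite{Gr}. For large
$p$ this action has order $p$, and $\zeta_p\in k(X[p])$. Now use
Theorem~\ref{T2}.
\end{proof}

In \cite[\S2]{Le}, as in \cite{Sch}, ramified primes are multiplied by
letting principal primes split in a large Hilbert class field. Combined with
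Prop.~\ref{P3}, this device brings the number of primes down to two, if we
ask only for the full class field tower.

\begin{thm}\label{T3}
Let $p\equiv3\bmod4$ be a prime such that $\Q(\sqrt{-p}\,)$ has class number
$h\ge9$; by \cite{ARW} this holds for all such $p>5923$. Let $L$ be a number
field containing $\zeta_p$ with two radical rational primes, each of which is
either $p$ or a quadratic nonresidue modulo $p$. Then $L$ has an infinite
class field tower.
\end{thm}

\begin{proof}
Let $k$ be the Hilbert class field of $\Q(\sqrt{-p}\,)$, so $r_1=0$ and
$r_2=h$. The prime ideals of $\Q(\sqrt{-p}\,)$ above $p$ and above the
nonresidues are principal, and therefore split completely in $k$. Thus
\eqref{EH} holds with $s=h$ and $f=(p-1)/2\ge11$, and the set $S$ of primes
of $k$ above the two given primes has $t=2h$ elements. They are radical in
$Lk$, because $k_v$ is contained in $\Q_p(\zeta_p)$ if $v\mid p$ and is
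unramified otherwise. Now
$$P_S(\tfrac13)\le1-\frac{h-1}3+\frac h6+\frac{6h}{3^{f+1}}
   =\frac43-h\Big(\frac16-\frac2{3^{f}}\Big)<0 .$$
So $Lk$ has an infinite $p$-class field tower, and $Lk/L$ is abelian and
unramified.
\end{proof}

\noindent{\bf Example.}
For every prime $p\equiv3\bmod8$ with $p>5923$, the splitting field of
$X^p-2p$ has an infinite class field tower. So has that of $X^p-2$, provided
that $2^{p-1}\not\equiv1\bmod p^2$.

\section{Class Groups of Kummer Extensions}

In this section $K=\Q(\zeta_p)$, and $L=K(\sqrt[p]{a}\,)$, where
$a\in\Q^\times$ is not a $p$-th power. Let $S$ be the set of rational primes
below the primes ramified in $L/K$, and $t=\#S$. If no prime of $S$ splits in
$K$, then {\sc Jehne}'s estimate \cite{Je}, which is the one used in
\cite{Le}, gives at best $\rank\Cl_p(L)\ge t-1$. Prop.~\ref{P3} gives a
quadratic bound. The filtration in the proof is the one studied by
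{\sc Schaefer} and {\sc Stubley} \cite{SS} for prime $a\equiv1\bmod p$.

\begin{thm}\label{T4}
We have
$$\rank\Cl_p(L)\ \ge\ \sum_{m=1}^{p-1}\max\big(0,\ t-2-\lfloor m/2\rfloor\big).$$
In particular, $\rank\Cl_p(L)\ge(t-2)^2$ if $t\ge2$ and $p\ge2t-3$.
\end{thm}

\begin{proof}
We use the notation of Section \ref{S2} with $k=\Q$ and $a_v=a$. Then
$L\subseteq M$ and $M/L$ is unramified, so it is enough to bound the
dimension of $H_1(H,\F)$, where $H=\Gal(M/L)$.

As $G/H\simeq\F(1)$, we have $R=\F[G/H]=\F[T]/(T^p)$ with $T$ of weight $1$.
Let $\fh\supseteq J$ be the kernel of $A\to R$. Then $\fh/J$ is generated by
$H-1$, and $\fh/(\fh I+J)\simeq H_1(H,\F)$. With $Y=I/(\fh I+J)$ we get an
exact sequence
$$0\lra H_1(H,\F)\lra Y\lra TR\lra0 ,$$
and $TR$ has dimension $1$ in each weight.

The $R$-module $Y$ is the quotient of $I/\fh I=\bigoplus RX_i$ by the
submodule generated by the images of the $y_l$. Give $T^eX_i$ the degree
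$e+w_i$. The image of $X_i$ in $TR$ has weight $w_i\le p-1$, so it is a
scalar multiple of $T^{w_i}$. Hence $I\to\bigoplus RX_i$ preserves degrees.
Modulo terms of degree $\ge p$, the image of $y_l$ vanishes if $m_l\ge p$; if
$m_l<p$ it has weight $m_l$, and so is homogeneous of degree $m_l$. For
$1\le m\le p-1$, the weight $m$ part of $Y$ therefore has dimension at least
$$\#\{i:w_i\le m\}-\#\{l:m_l\le m\}\ \ge\ t-1-\lfloor m/2\rfloor ,$$
where we have used \eqref{EQ} and $c=0$. Subtracting $1$ for $TR$ and summing
over $m$ proves the first claim. If $t\ge2$ and $p\ge2t-3$, the sum is
$(t-2)+2\big((t-3)+\dots+1\big)=(t-2)^2$.
\end{proof}

Our last result shows that, for regular $p$, the number four in
Theorem \ref{T1} and Corollary \ref{C1} cannot be lowered, and that
Theorem \ref{T4} is sharp for $t=3$.

\begin{thm}\label{T5}
Let $p\ge5$ be regular, and let $q$ be a prime that is a primitive root
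modulo $p^2$. There are infinitely many primes $\ell$ such that, for
$a=q\ell$, we have $S=\{p,q,\ell\}$ and the maximal unramified $p$-extension
of $L$ has degree $p$.
\end{thm}

\begin{proof}
Put $F=K(\sqrt[p]{q}\,)$, $C=\Gal(F/K)$ and
$\Gamma=\Gal(F/\Q)=C\rtimes\Delta$; the prime $p$ is totally ramified in $F$.
Up to isomorphism there is a unique two-dimensional $\F[\Gamma]$-module $V$
with submodule $\F(2)$ and quotient $\F(1)$ on which $C$ acts nontrivially.
Its dual $V^*=\Hom(V,\mu_p)$ has the unique simple submodule $\F$, with
quotient $\F(-1)$.

We first choose $\ell$. Let $\Sigma=\{p,q,\infty\}$. Since $V^*$ has a fixed
line and complex conjugation has eigenvalues $\pm1$ on it, Tate's formula
gives $\dim H^1(G_\Sigma(\Q),V^*)\ge2$. On the other hand,
$H^1(\Gamma,V^*)=\Hom_\Delta(C,\F(-1))=0$ because $p\ge5$. So for
$F'=F(\zeta_{p^2})$, whose group is $\Gamma\times\Z/p\Z$, the space
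$H^1(F'/\Q,V^*)$ has dimension $1$. Hence some cocycle $b$ of $G_\Sigma(\Q)$
with values in $V^*$ has nonzero restriction to $F'$. The image of this
restriction is a submodule, so it contains $\F$.

Let $\sigma\in G_\Sigma(\Q)$ act on $\mu_{p^2}$ with order $p-1$. Then $\F$ is
not contained in $(\sigma-1)V^*$. Multiplying $\sigma$ by an element fixing
$F'$, we can arrange that $b(\sigma)\notin(\sigma-1)V^*$. By Chebotarev's
theorem there are infinitely many primes $\ell$ of order $p-1$ modulo $p^2$
at which the class of $b$ is locally nonzero. Such an $\ell$ is inert in $K$
and is a $p$-th power in $\Q_p$, and $S=\{p,q,\ell\}$.

Let $L^\infty$ be the maximal unramified $p$-extension of $L$, and
$G=\Gal(L^\infty/K)$. As $p$ is regular, $G$ is generated by its inertia
groups, which have order $p$. Thus $G^{\rm ab}$ is generated by three
$\Delta$-stable subgroups isomorphic to $\Gal(L/K)\simeq\F(1)$. By Kummer
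theory, the corresponding extension of $K$ lies in
$K(\sqrt[p]{p},\sqrt[p]{q},\sqrt[p]{\ell}\,)$. It contains $\sqrt[p]{q}$ and
$\sqrt[p]{\ell}$. It does not contain $\sqrt[p]{p}$, which would make the
ramification index over $K$ at $p$ equal to $p^2$. So
$G^{\rm ab}\simeq\F(1)^2$, and it remains to show that $G$ is abelian.

Suppose it is not. Then $G/[G,[G,G]]$ is the nonabelian group of order $p^3$
and exponent $p$, with centre $\F(2)$. The corresponding field $N$ is normal
over $\Q$, and $\Gal(N/F)\simeq V$. Let $D\subseteq\Gal(N/\Q)$ be a
decomposition group at $p$; it maps onto $\Gamma$. Since $N/F$ is unramified
above $p$ and $D$ is abelian modulo inertia, $D$ centralizes $D\cap V$. But
$V^\Gamma=0$, so $D$ is a complement to $V$. The resulting splitting defines
a class $\gamma\in H^1(\Q,V)$ that is unramified outside $S$ and trivial at
$p$. Its image in $H^1(\Q,\mu_p)=\Q^\times/\Q^{\times p}$ is $\ell^iq^j$ with
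$p\nmid i$, and triviality at $p$ forces $p\mid j$.

For $v=q$ and $v=\ell$ we have $H^1(\Q_v,\F(2))=0$, because
$v^2\not\equiv1\bmod p$. Hence $H^1(\Q_v,V)$ injects into
$\Q_v^\times/\Q_v^{\times p}$, which has order $p$ and is generated by $v$.
Consequently $\gamma$ is trivial at $q$ and generates $H^1(\Q_\ell,V)$. By
local duality, $b\cup\gamma\in H^2(\Q,\mu_p)$ has nonzero invariant at
$\ell$. All its other invariants vanish, and this contradicts the
reciprocity law.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW} S. Arno, M. L. Robinson, F. S. Wheeler,
{\em Imaginary quadratic fields with small odd class number},
Acta Arith. {\bf 83} (1998), 295--330.

\bibitem{Br} A. Brumer,
{\em Ramification and class towers of number fields},
Michigan Math. J. {\bf 12} (1965), 129--131.

\bibitem{Er} M. Ershov,
{\em Golod--Shafarevich groups: a survey},
Internat. J. Algebra Comput. {\bf 22} (2012), no.~5.

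\bibitem{Fu} Y. Furuta,
{\em On class field towers and the rank of ideal class groups},
Nagoya Math. J. {\bf 48} (1972), 147--157.

\bibitem{GS} E. S. Golod, I. R. Shafarevich,
{\em On the class field tower},
Izv. Akad. Nauk SSSR Ser. Mat. {\bf 28} (1964), 261--272.

\bibitem{Gr} A. Grothendieck,
{\em Mod\`eles de N\'eron et monodromie},
SGA 7 I, Expos\'e IX, Lecture Notes in Math. {\bf 288}, Springer, 1972.

\bibitem{Ha} O. Hamza,
{\em Zassenhaus and lower central filtrations of pro-$p$ groups considered
as modules}, J. Algebra {\bf 633} (2023), 172--204.

\bibitem{Je} W. Jehne,
{\em On knots in algebraic number theory},
J. Reine Angew. Math. {\bf 311/312} (1979), 215--254.

\bibitem{JM} K. Joshi, C. McLeman,
{\em Infinite Hilbert class field towers from Galois representations},
arXiv:1005.3003.

\bibitem{KL} H. Kisilevsky, J. Labute,
{\em On a sufficient condition for the $p$-class tower of a CM-field to be
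infinite}, Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989, 556--560.

\bibitem{KV} H. Koch, B. B. Venkov,
{\em \"Uber den $p$-Klassenk\"orperturm eines imagin\"ar-quadratischen
Zahlk\"orpers}, Ast\'erisque {\bf 24--25} (1975), 57--67.

\bibitem{Le} F. Lemmermeyer,
{\em Ideal class groups of cyclotomic number fields II},
Acta Arith. {\bf 84} (1998), 59--70.

\bibitem{Les} J. Leshin,
{\em On infinite class field towers ramified at three primes},
New York J. Math. {\bf 20} (2014), 27--33.

\bibitem{LX} Q. Liu, Z. Xing,
{\em Infinite class field tower with small root discriminant},
arXiv:2406.00797.

\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg,
{\em Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem{SS} K. Schaefer, E. Stubley,
{\em Class groups of Kummer extensions via cup products in Galois
cohomology}, Trans. Amer. Math. Soc. {\bf 372} (2019), 6927--6980.

\bibitem{Sch} R. Schoof,
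{\em Infinite class field towers of quadratic fields},
J. Reine Angew. Math. {\bf 372} (1986), 209--220.

\bibitem{Si} J. H. Silverman,
{\em Advanced Topics in the Arithmetic of Elliptic Curves}, Springer, 1994.

\bibitem{Vi} E. B. Vinberg,
{\em On the theorem concerning the infinite-dimensionality of an associative
algebra}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 29} (1965), 209--214.

\end{thebibliography}

\end{document}
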